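\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BE}{\textup{(BE)}}
\newcommand{\W}{\textup{(W)}}
\newcommand{\WB}{\textup{(W$_B$)}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

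\title[Fundamental groups and weighted curvature]{Fundamental groups and weighted curvature without bounds on the density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed $n$-manifold with almost nonnegative Bakry--\'Emery Ricci curvature has a nilpotent subgroup whose index, step and number of generators are bounded in terms of $n$ alone. Nothing is assumed about the potential. In particular, finiteness of the fundamental group is not the only obstruction to positive Bakry--\'Emery Ricci curvature. For the Ricci curvature of the weighted connection, and hence for weighted sectional curvature, we prove Gromov's bound on the number of generators and the Fukaya--Yamaguchi structure theorem, again for arbitrary densities. The proofs apply additive combinatorics to the deck transformations that shorten a random geodesic network. They use no limit spaces.
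\end{abstract}

\maketitle

\section{Introduction}

A manifold with density is a Riemannian manifold $(M^n,g)$ together with a smooth function $\phi$. Wylie and Yeroshkin \cite{WY} attach to it the connection
\[
\nabla^\phi_XY=\nabla_XY-d\phi(X)Y-d\phi(Y)X .
\]
Following \cite{Wy15,KeW}, Kennard, Wylie and Yeroshkin \cite{KWY} developed a comparison theory for its sectional curvature
\[
\overline{\sec}_\phi(U,V)=\sec(U,V)+\Hess\phi(U,U)+d\phi(U)^2 .
\]
With $f=(n-1)\phi$, the Ricci tensor of the connection is
\[
\Ric^\phi=\Ric_f+(n-1)\,d\phi\otimes d\phi ,
\]
where $\Ric_f=\Ric+\Hess f$ is the Bakry--\'Emery tensor.

A basic question is whether a weighted curvature bound restricts the topology of a closed manifold as much as the unweighted bound does. It is asked for $\Ric_f$ in \cite[Section 7]{WW} and for $\overline{\sec}_\phi$ in \cite[Section 2.2]{KWY}. Some restrictions are lost. Building on the gluing theorems of Reiser and Tripaldi \cite{RT}, Li \cite{Li} recently obtained $\Ric_f>0$ on homotopy spheres that have no metric with $\Ric\ge0$.

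This paper studies the question for the fundamental group. Under a lower sectional curvature bound, the structure of $\pi_1$ was worked out by Gromov \cite{Gr}, Fukaya and Yamaguchi \cite{FY}, and Kapovitch, Petrunin and Tuschmann \cite{KPT}. Kapovitch and Wilking \cite{KaW} extended these results to Ricci curvature. They bound the number of generators, and for almost nonnegative curvature they find a nilpotent subgroup of bounded index.

Two kinds of results are known for closed manifolds with density. The first kind holds for every density: $\pi_1$ is finite if the curvature is positive, and virtually abelian if it is nonnegative \cite{Lo,WY,Wy17}. These results say nothing about which finite groups occur. The second kind is uniform, but needs a bound on the density. Jaramillo \cite{Ja} bounds the number of generators in terms of $\sup|f|$. The constants in the Margulis lemma for $\mathrm{RCD}(K,N)$ spaces \cite{DSZZ} depend on $N$, and the $N$ needed for a given manifold with $\Ric_f>0$ depends on $f$. Our main result shows that no such dependence is necessary.

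\begin{theorem}\label{thm:BE}
For every $n\ge2$ there are $\ep(n)>0$ and $C(n)$ with the following property. Let $(M^n,g)$ be a closed Riemannian manifold with $\diam(M)\le\ep(n)$, and suppose that $\Ric_f\ge-(n-1)g$ for some smooth function $f$. Then $\pi_1(M)$ has a nilpotent subgroup whose index, step and number of generators are at most $C(n)$.
\end{theorem}

By scaling, the theorem applies to every closed manifold with $\Ric_f\ge0$. In each dimension $n\ge4$ it gives closed manifolds with finite fundamental group that do not admit $\Ric_f>0$ (Example \ref{ex:groups}). To our knowledge these are the first such examples.

Our other results use the following conditions.

\begin{definition}
A manifold with density $(M^n,g,\phi)$ satisfies
\begin{itemize}[leftmargin=4em]
\item[\BE] if $\Ric_f\ge-(n-1)g$;
\item[\W] if $\phi\ge0$ and $\Ric^\phi\ge-(n-1)e^{-4\phi}g$;
\item[\WB] if it satisfies \W{} and $\phi\le B$.
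\end{itemize}
\end{definition}

The factor $e^{-4\phi}$ and the normalization $\phi\ge0$ are those used in \cite{KWY} to define the lower weighted sectional curvature bound $\underline\kappa_g$ of a metric. A closed manifold with $\underline\kappa_g>-1$ satisfies \W{} for some $\phi$.

\begin{theorem}\label{thm:gen}
If a closed $n$-manifold of diameter at most $D$ satisfies \BE{} or \W, then its fundamental group is generated by at most $C(n,D)$ elements.
\end{theorem}

\begin{theorem}\label{thm:W}
If a closed $n$-manifold of diameter at most $\ep(n)$ satisfies \W, then its fundamental group is virtually nilpotent. Moreover, it has a subgroup of index at most $C(n)$ whose commutator subgroup is nilpotent.
\end{theorem}

After scaling, these give the theorems of Gromov and of Fukaya and Yamaguchi for weighted sectional curvature.

\begin{corollary}
There are $\ep(n)>0$ and $C(n)$ such that, if $(M^n,g)$ is closed and $\underline\kappa_g\diam(M)^2>-\ep(n)$, then $\pi_1(M)$ has at most $C(n)$ generators, is virtually nilpotent, and has a solvable subgroup of index at most $C(n)$. This applies to all closed manifolds of positive weighted sectional curvature.
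\end{corollary}

Under a $C^0$ bound on the density we obtain nilpotency with bounded index for the weighted connection as well, and $M$ need not be closed.

\begin{theorem}\label{thm:local}
Let $(M^n,g,\phi)$ be complete and satisfy \WB, and let $p\in M$. The subgroup of $\pi_1(M,p)$ generated by the loops of length at most $\ep(n,B)$ has a nilpotent subgroup whose index, step and number of generators are at most $C(n,B)$.
\end{theorem}

\begin{remark}
In the unweighted case, \cite{KaW} gives a nilpotent basis of length at most $n$. We do not recover this sharp bound. We also do not know whether the dependence on $B$ in Theorem \ref{thm:local} can be removed for closed manifolds of small diameter.
\end{remark}

The proof in \cite{KaW} rests on Cheeger--Colding theory. Without control of $f$, even the Bishop--Gromov inequality fails (Example \ref{ex:drift}), so we argue differently. First, geodesics can be cut into pieces of equal $\nabla^\phi$-length with a Jacobian bound that does not involve $\phi$. This gives a doubling inequality for $\pi_1$. As in \cite{BGT}, the structure theorem for approximate groups then reduces the problem to a finite subgroup $H$.

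To study $H$, call a deck transformation $a$ a \emph{shortcut} for a pair of points $(x,y)$ if $d(x,ay)<d(x,y)$. A typical pair has many shortcuts. On the other hand, shortcuts for the pieces of a minimizing geodesic cannot multiply to the identity. This bounds the ranks and the nonabelian simple sections of $H$. For nilpotency we replace the geodesic by an energy minimizing tree whose two end edges behave like independent random pairs. Their sets of shortcuts must share a large Fourier coefficient. This singles out a bounded set of characters, which conjugation has to permute.

Several ingredients are adapted from other work. The subdivision estimate is modeled on the segment inequality of \cite{CC} and uses the Laplacian comparison of \cite{WY}. The test fields in Lemma \ref{lem:twopoint} are those used by Bamler \cite{Ba} for super Ricci flows. Lemma \ref{lem:contact} is an Alexandrov--Bakelman--Pucci estimate of the kind found in \cite{Ca,CMS,WZ}; compare \cite{Sa} for $\Ric^\phi$. We use it much as Kim and Pass \cite{KP} bound the density of a barycenter. The iteration in Proposition \ref{prop:abelian} is the energy increment argument of additive combinatorics.

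Section 2 contains notation, the results from group theory that we quote, and examples. Section 3 proves the comparison estimates. Section 4 introduces shortcuts and proves Theorems \ref{thm:gen} and \ref{thm:W}. Section 5 constructs the networks and proves Theorems \ref{thm:BE} and \ref{thm:local}.

\section{Preliminaries and Examples}

\subsection{Notation}

Manifolds are connected and have dimension $n\ge2$. Balls are closed. We use the two measures
\[
\nu=e^{-f}\,d\mathrm{vol}_g,\qquad \mu=e^{-2\phi}\nu=e^{-(n+1)\phi}\,d\mathrm{vol}_g ,
\]
and write $\mu^k,\nu^k$ for their products. The measure $\mu$ is parallel for $\nabla^\phi$, while $\nu$ is the reference measure for $\Delta_f=\Delta-g(\nabla f,\nabla\,\cdot\,)$. Along a unit speed geodesic $\sigma$, the function $s(t)=\int_0^te^{-2\phi\circ\sigma}$ is an affine parameter for $\nabla^\phi$.

The distance to a point or set $p$ is denoted by $r_p$. A pair $(p,q)$ is \emph{regular} if $q$ is not in the cut locus of $p$. For a regular pair we put
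\[
\ell(p,q)=\Delta_f\big(\tfrac12r_p^2\big)(q).
\]
An \emph{upper barrier} for a function $F$ at $x$ is a smooth function $\bar F\ge F$ near $x$ with $\bar F(x)=F(x)$.

\subsection{Results from group theory}

A finite symmetric subset $\mathcal A\ni1$ of a group is a \emph{$k$-approximate group} if $\mathcal A^2\subset X\mathcal A$ for a symmetric set $X\subset \mathcal A^3$ with $|X|\le k$. We use the following facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G:BGT} If $\mathcal A$ is a $k$-approximate group, there are a subgroup $G$ and a finite normal subgroup $H\subset\mathcal A^4$ of $G$ such that $C(k)$ left cosets of $G$ cover $\mathcal A$, and $G/H$ is nilpotent with step and number of generators at most $C(k)$ \cite[Theorem 1.6]{BGT}.
\item\label{G:Olson} For $p$ prime, every sequence of $k(p-1)+1$ elements of $\Z_p^k$ has a nonempty subsequence with sum zero \cite{Ol}.
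\item\label{G:Gowers} Suppose a nonabelian finite simple group $K$ has subsets $S_1,S_2,S_3$ of size at least $\delta|K|$ with $1\notin S_1S_2S_3$. Then $|K|\le C(\delta)$. Indeed, $K$ has a nontrivial representation of degree at most $\delta^{-3}$ by \cite[Theorem 3.3]{Go}, and Jordan's theorem on finite linear groups applies.
\item\label{G:GL} If every Sylow subgroup of a finite group has $k$ generators, then the group has $k+1$ generators \cite{Gu,Lu}.
\item\label{G:Malcev} A solvable linear group of degree $k$ over an algebraically closed field has a triangularizable subgroup of index at most $C(k)$ (Mal'cev; see \cite[Theorem 3.6]{We}).
\end{enumerate}

We also need two elementary facts about a group with a symmetric generating set $T\ni1$.

\begin{enumerate}[label=(G\arabic*),resume]
\item\label{G:orbit} If the group acts on a set and a subset $X$ satisfies $|T^kX|\le k$, then $T^kX$ is invariant. The reason is that the sets $T^iX$ increase strictly until they become invariant.
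\item\label{G:index} A subgroup of index at most $k$ is generated by its intersection with $T^{2k}$. If $T$ is finite, the intersection of all subgroups of index at most $k$ has index at most $C(k,|T|)$.
\end{enumerate}

\subsection{Examples}

\begin{example}\label{ex:drift}
On $\R^n$ the function $f=\lambda x_1$ gives $\Ric_f=0$, and the ratio $\nu(B(0,2))/\nu(B(0,1))$ tends to infinity with $\lambda$. Hyperbolic space of curvature $-\lambda^2$ has $\Ric_f\ge0$ for $f=\frac12(n-1)\lambda^2r_p^2$. Thus \BE{} gives neither a doubling constant for $\nu$ nor a bound on the packing numbers of balls.
\end{example}

\begin{example}\label{ex:groups}
Fix $n\ge4$. Every finite group is the fundamental group of a closed $n$-manifold. By Theorem \ref{thm:BE}, such a manifold does not admit $\Ric_f\ge0$ if its group is $\Z_2^k$, the alternating group $A_k$, or the affine group $\Z_p\rtimes\Z_p^\times$, once $k$ or the prime $p$ is large. In the last case, note that every nilpotent subgroup has index at least $p-1$. By Theorems \ref{thm:gen} and \ref{thm:W}, the first two families also exclude $\Ric^\phi\ge0$, and hence positive weighted sectional curvature.
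\end{example}

\begin{example}
Bru\`e, Naber and Semola \cite{BNS} construct closed manifolds of a fixed dimension with $\Ric>0$ whose fundamental groups have no abelian subgroups of uniformly bounded index. So ``nilpotent'' cannot be replaced by ``abelian'' in Theorem \ref{thm:BE}, even for positive curvature.
\end{example}

\section{Comparison estimates}

Throughout this section $(N^n,g,\phi)$ is a manifold with density and $g$ is complete.

\subsection{Laplacian comparison}

Let $\sigma$ be a unit speed geodesic from $p$. Before the cut point, set $h(t)=\frac1{n-1}\Delta_fr_p(\sigma(t))$. Since $\Delta r_p=(n-1)(h+\phi')$, the traced Riccati inequality reads
\begin{equation}\label{eq:riccati}
h'\le-(h+\phi')^2-\frac{\Ric_f(\sigma',\sigma')}{n-1}=-h^2-2\phi'h-\frac{\Ric^\phi(\sigma',\sigma')}{n-1}.
\end{equation}

\begin{lemma}\label{lem:laplace}
Under \BE{} or \W{} we have $h\le e^{-2\phi}/s+t$.
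\end{lemma}

\begin{proof}
Under \W, the function $Y=e^{2\phi}h$ satisfies $dY/ds\le1-Y^2$. Hence $Y\le\coth s\le1/s+s$. Since $\phi\ge0$, we have $e^{-2\phi}s\le t$, and the claim follows.

Under \BE, put $\zeta=h-t$. Then $\zeta'\le-(\zeta+t+\phi')^2$. Suppose $\zeta(t_0)>0$. Then $\zeta>0$ on $(0,t_0]$, and there $\zeta'\le-\zeta^2-2\phi'\zeta$. So $Y=e^{2\phi}\zeta$ satisfies $d(1/Y)/ds\ge1$, which gives $Y\le1/s$.
\end{proof}

In particular, under \WB{} every regular pair satisfies
\begin{equation}\label{eq:ellW}
\ell(p,q)\le1+(n-1)\big(e^{2B}+d(p,q)^2\big).
\end{equation}
Under \BE{} there is no such bound, but we have the following substitute.

\begin{lemma}\label{lem:twopoint}
Assume \BE. Let $(p,q)$ be a regular pair with $d(p,q)\le R$ and midpoint $c$.
\begin{enumerate}
\item $\ell(p,q)+\ell(q,p)\le C(n,R)$.
\item $\ell(q,p)\le C(n,R)-2\ell(p,c)$.
\item If $\ell(p,q)\ge-\Lambda$ and $\ell(q,p)\ge-\Lambda$, then the oscillation of $\phi$ on the segment from $p$ to $q$ is at most $C(n,R,\Lambda)$.
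\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $d=d(p,q)>0$, so that $\ell(p,q)=1+d\,\Delta_fr_p(q)$. Let $E_i$ be a parallel orthonormal frame normal to the segment. The index lemma, applied to the fields $\sin(\frac{\pi t}{2d})E_i$ and $\cos(\frac{\pi t}{2d})E_i$, gives
\[
\Delta r_p(q)+\Delta r_q(p)\le\frac{(n-1)\pi^2}{4d}-\int_0^d\Ric(\sigma',\sigma')\,dt .
\]
Subtracting $f'(d)-f'(0)$ replaces $\Delta$ by $\Delta_f$ and $\Ric$ by $\Ric_f$. This proves (1).

We have $\frac12r_q^2\le r_c^2+d(c,q)^2$, with equality at $p$. Hence $\ell(q,p)\le2\ell(c,p)$, and (2) follows from (1) for the pair $(p,c)$.

Under the hypothesis of (3) we have $h(d)\ge-C/d$, and (2) gives $h(d/2)\le C/d$. Since $h'\le1-(h+\phi')^2$, it follows that $|h|\le C/d$ on $[d/2,d]$ and that $\int_{d/2}^d(h+\phi')^2\le C/d$. By the Cauchy--Schwarz inequality, $\int_{d/2}^d|\phi'|\le C$. The other half of the segment is treated symmetrically.
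\end{proof}

\subsection{Subdivision of geodesics}

For a regular pair $(x,y)$, let $\gamma_{xy}:[0,1]\to N$ be the minimizing geodesic, parametrized proportionally to $s$. Given an integer $m\ge1$, the \emph{pieces} of $(x,y)$ are the pairs
\[
\Pi_i(x,y)=\big(\gamma_{xy}(\tfrac{i-1}m),\gamma_{xy}(\tfrac im)\big),\qquad i=1,\dots,m .
\]

\begin{lemma}\label{lem:pieces}
Assume \BE{} or \W, and let $R>0$.
\begin{enumerate}
\item For $x\in N$ and $0<\theta\le1$, the map $y\mapsto\gamma_{xy}(\theta)$ pushes $\mu|_{B(x,R)}$ forward to a measure that is at most $e^{nR^2/2}\theta^{-n}\mu$.
\item Each $\Pi_i$ pushes $\mu^2|_{\{d\le R\}}$ forward to a measure that is at most $e^{nR^2}m^n\mu^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In polar coordinates at $x$ with radial variable $s$, write $d\mu=\mathcal J(s,\xi)\,ds\,d\xi$. Since $ds=e^{-2\phi}dt$, the function $\mathcal J$ is also the density of $\nu$ with respect to $dt\,d\xi$. So $\partial_t\log\mathcal J=(n-1)h$. By Lemma \ref{lem:laplace}, $\mathcal J s^{1-n}e^{-(n-1)t^2/2}$ is nonincreasing along each ray. Thus $\mathcal J(s,\xi)\le e^{nR^2/2}\theta^{1-n}\mathcal J(\theta s,\xi)$, which proves (1).

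For (2), apply (1) at $x$ with $\theta=i/m$. Then keep the new second point fixed, and apply (1) at that point with $\theta=1/i$.
\end{proof}

\subsection{Contact sets}

\begin{lemma}\label{lem:contact}
Assume \BE{} or \WB. Let $F$ be a locally semiconcave function on $N$, let $X\subset N$ be measurable, and let $R>0$ and $\Lambda\in\R$. Let $\mathcal W$ be the set of $w\in N$ for which there is $x\in X\cap B(w,R)$ such that
\begin{itemize}
\item $x$ minimizes $F+\frac12r_w^2$, and
\item $F$ has an upper barrier $\bar F$ at $x$ with $\Delta_f\bar F(x)\le\Lambda$.
\end{itemize}
Then the outer $\nu$-measure of $\mathcal W$ is at most $\Theta\,\nu(X)$. Here $\Theta=e^{\Lambda+nR^2}$ under \BE, and $\Theta=\Theta(n,R,\Lambda,B)$ under \WB.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed set of points $x$ that minimize $F+\frac12r_w^2$ for some $w\in B(x,R)$. At such a point, $F$ is touched from below by a constant minus $\frac12r_w^2$, and these functions are locally uniformly semiconvex. So $F$ is differentiable on $\mathcal C$, with locally uniform two-sided quadratic bounds on the remainder. It follows that $\nabla F$ is locally Lipschitz on $\mathcal C$, and that $w=T(x):=\exp_x\nabla F$.

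At almost every $x\in\mathcal C$, the function $F$ has a Hessian in the sense of Alexandrov, and $dT_x=Y(1)$. Here $Y$ is the Jacobi tensor along $t\mapsto\exp_x(t\nabla F)$ with $Y(0)=I$ and $Y'(0)=\Hess F$; see \cite{CMS}. Put $J(t)=e^{f(0)-f(t)}\det Y(t)$. By the area formula, it suffices to show $J(1)\le\Theta$ at those of these points where the barrier exists.

Since $x$ is a minimizer, $\Hess F(V(0),V(0))$ plus the index form of $V$ is nonnegative for every field $V$ with $V(1)=0$. Hence $Y(t)$ is invertible for $t<1$. The symmetric tensor $\mathcal U=Y'Y^{-1}$ satisfies the Riccati equation, and $(\log J)'=\tr\mathcal U-f'$. The barrier gives $(\log J)'(0)\le\Lambda$.

Under \BE{} we have $(\log J)''\le-|\mathcal U|^2+(n-1)R^2$, and the claim follows.

Now assume \WB. Let $E$ be a parallel unit field tangent to the geodesic, or any unit vector if the geodesic is constant. Put $k=g(\mathcal UE,E)$, and define $h$ by $(\log J)'=k+(n-1)h$. Then $k'=-|\mathcal UE|^2\le-k^2$ on $[0,1)$. So $\xi=1+k(0)$ is nonnegative, and $\exp\int_0^1k\le\xi$. Also $|\mathcal U|^2-|\mathcal UE|^2\ge(\tr\mathcal U-k)^2/(n-1)$, so $h$ satisfies \eqref{eq:riccati} along this geodesic, whose speed is at most $R$. Thus $(e^{2\phi}h)'\le R^2$, and
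\[
\int_0^1h\le a\,h(0)+R^2,\qquad\text{where } a=\int_0^1e^{2\phi(0)-2\phi(t)}\,dt\in[e^{-2B},e^{2B}].
\]
Since $(n-1)h(0)\le\Lambda+1-\xi$, we conclude that
\[
J(1)\le\xi e^{a(\Lambda+1-\xi)+nR^2}\le a^{-1}e^{a(\Lambda+1)+nR^2}.\qedhere
\]
\end{proof}

\section{Shortcuts}

\subsection{Preliminaries}

We set up the four theorems together. Let $\widetilde M$ be the universal cover and fix $o\in\widetilde M$. In Theorem \ref{thm:local}, take $o$ over $p$ and let $\Gamma$ be the subgroup in the statement. In the other theorems let $\Gamma=\pi_1(M)$. Put
\[
\Gamma(R)=\{a\in\Gamma: d(o,ao)\le R\}.
\]
In Theorem \ref{thm:gen} we may assume $D\ge1$, and $\Gamma(2D)$ generates $\Gamma$. In the other three theorems we put $D=1$ and assume $\ep\le1$; there $\Gamma(2\ep)$ generates $\Gamma$.

A constant is \emph{controlled} if it depends only on $n$, on $D$, and, in Theorem \ref{thm:local}, on $B$. The letter $C$ denotes controlled constants. They never depend on $\ep$, which is chosen last.

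\begin{lemma}\label{lem:doubling}
For each $R\ge1$ there is a constant $C_R$, depending only on $R$ and controlled constants, such that
\[
|\Gamma(R)|\le C_R|\Gamma(3D)|,\qquad \mu(B(o,R))\le C_R\,\mu(B(o,4D)).
\]
The second inequality also holds for $\nu$.
\end{lemma}

\begin{proof}
Suppose first that $M$ is closed with diameter at most $D$ and $\Gamma=\pi_1(M)$. Choose a Borel fundamental domain $\Omega\subset B(o,D)$. Let $V(t)=\int_\Omega\mu(B(x,t))\,d\mu(x)$. This is the measure of $\{d\le t\}$ in the quotient of $\widetilde M\times\widetilde M$ by the diagonal action. The maps $\Pi_i$ are equivariant, so Lemma \ref{lem:pieces}(2) holds in this quotient. Among the $m$ pieces of a pair at distance at most $mD$, one has length at most $D$. Therefore
\[
V(mD)\le e^{nm^2D^2}m^{n+1}V(D).
\]
We have $V(D)\le\mu(M)^2|\Gamma(3D)|$, and $V(mD)\ge\mu(M)^2|\Gamma(R)|$ when $mD\ge R+2D$. This proves the first inequality. The other two follow, because $B(o,R)\subset\Gamma(R+D)\Omega$ and $\Gamma(3D)\Omega\subset B(o,4D)$.

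In the case of Theorem \ref{thm:local}, apply Lemma \ref{lem:pieces}(1) with $\theta=e^{-2B}/(2R)$. It gives $\mu(B(x,R))\le C_R\,\mu(B(x,\frac12))$ for all $x$, and $\nu$ is comparable to $\mu$. By the usual packing argument, $B(o,R)$ is covered by a bounded number of unit balls. Each of them contains at most $|\Gamma(2)|$ points of the orbit of $o$.
\end{proof}

Let $\mathcal A=\Gamma(6D)$. Choose a maximal set $X\subset\mathcal A^2$ for which the translates $x\Gamma(3D)$, $x\in X$, are disjoint. Then $|X|\le|\Gamma(15D)|/|\Gamma(3D)|\le C$ and $\mathcal A^2\subset X\mathcal A$. So $\mathcal A$ is a $C$-approximate group. By \ref{G:BGT} we can fix subgroups $H\lhd G\le\Gamma$ such that
\begin{itemize}
\item $H\subset\Gamma(24D)$;
\item $G/H$ is nilpotent, with step and number of generators at most $C$;
\item $\Gamma(6D)$ is covered by $C$ left cosets of $G$.
\end{itemize}
In the three theorems that involve $\ep$, we apply \ref{G:orbit} to the action on $\Gamma/G$ and obtain
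\begin{equation}\label{eq:index}
[\Gamma:G]\le C\quad\text{when $\ep$ is small enough.}
\end{equation}

A \emph{section} of $H$ is a group $K=H_1/H_0$ with $H_0\lhd H_1\le H$. It acts freely on $N=\widetilde M/H_0$, preserving $g$ and $\phi$. For $j=0,1,2$, let $U_j\subset N$ be the image of $H\cdot B(o,R_j)$, where $R_j=4\cdot20^jD$. These sets are compact and $K$-invariant, and $\diam U_j\le8R_j$. So $U_{j+1}$ contains every point within distance $2\diam U_j$ of $U_j$. If $\psi\in G\cap\Gamma(1)$ normalizes $H_0$, then $\psi$ acts on $N$ and $\psi U_j\subset U_{j+1}$.

The estimates of Section 3 are unchanged when $\mu$ and $\nu$ are multiplied by constants. We use this freedom to arrange that $\mu(U_0)=\nu(U_0)=1$. By Lemma \ref{lem:doubling},
\[
\mu(U_2)\le C,\qquad\nu(U_2)\le C,
\]
with $C$ independent of the section.

\subsection{Bounds on sections}

\begin{definition}
Let $K$ be a section of $H$. The set of \emph{shortcuts} for a pair $(x,y)$ in $N$ is
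\[
S_K(x,y)=\{a\in K: d(x,ay)<d(x,y)\}.
\]
\end{definition}

\begin{lemma}\label{lem:shortcuts}
\begin{enumerate}
\item For almost every $(x,y)$, the numbers $d(x,ay)$, $a\in K$, are distinct. For $t>0$, the pairs with $|S_K(x,y)|<t$ make up a fraction at most $\lceil t\rceil/|K|$ of $U_j\times U_j$, with respect to either $\mu^2$ or $\nu^2$.
\item Let $x_0,\dots,x_m$ lie in this order on a minimizing geodesic. If the elements $a_i\in S_K(x_{i-1},x_i)\cup\{1\}$ are not all trivial, then $a_1\cdots a_m\in S_K(x_0,x_m)$. In particular, $a_1\cdots a_m\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct points $v,w$, the set $\{r_v=r_w\}$ has measure zero, because $\nabla r_v\ne\nabla r_w$ on it away from the two cut loci. This gives the first assertion. When the distances are distinct, $|S_K(x,ay)|$ takes each of the values $0,\dots,|K|-1$ exactly once as $a$ runs through $K$. Since the measures are invariant, (1) follows.

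For (2), the broken geodesic through $x_0,\ a_1x_1,\ a_1a_2x_2,\ \dots,\ a_1\cdots a_mx_m$ has length $\sum d(x_{i-1},a_ix_i)<d(x_0,x_m)$.
\end{proof}

\begin{proposition}\label{prop:sections}
Let $K$ be a section of $H$.
\begin{enumerate}
\item If $K\cong\Z_p^k$ with $p$ prime, then $k\le C$.
\item If $K$ is nonabelian and simple, then $|K|\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), cut each regular pair in $U_0\times U_0$ into $m=k(p-1)+1$ pieces. These lie in $U_1\times U_1$. By \ref{G:Olson} and Lemma \ref{lem:shortcuts}(2), some piece has no shortcut. Lemmas \ref{lem:pieces}(2) and \ref{lem:shortcuts}(1) then give $1\le Cm^{n+1}p^{-k}$. For $k>n+1$ this implies $2^{k-n-1}\le Ck^{n+1}$, which bounds $k$.

For (2), take $m=3$. By the same two lemmas, the pairs in $U_0\times U_0$ having a piece with fewer than $\delta|K|$ shortcuts have measure at most $C(\delta+1/|K|)$. Choose a controlled $\delta>0$ with $C\delta<\frac12$. Unless $|K|\le2C$, there is a pair whose three pieces each have at least $\delta|K|$ shortcuts. Now apply Lemma \ref{lem:shortcuts}(2) and \ref{G:Gowers}.
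\end{proof}

Apply part (1) to the Frattini quotients of the Sylow subgroups of $H$. By \ref{G:GL}, the group $H$ has at most $C$ generators, and hence so does $G$. By \ref{G:index}, \emph{any intersection of subgroups of $G$ of uniformly controlled index has controlled index.}

Fix a maximal chain of normal subgroups of $G$ from $1$ to $H$, and call its quotients the \emph{chief factors}. Each of them is a direct power of a simple group. By Proposition \ref{prop:sections}, the abelian ones have controlled rank and the nonabelian ones have controlled order.

\begin{proof}[Proof of Theorem \ref{thm:gen}]
The group $\Gamma$ is generated by $G$ together with representatives of the $C$ cosets that cover $\Gamma(6D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
By \eqref{eq:index} it suffices to treat $G$. The centralizer of $H$ in $G$ has finite index and is nilpotent.

Let $G_1$ be the common centralizer in $G$ of the nonabelian chief factors. It has controlled index, and it is solvable because these factors have trivial center. By \ref{G:Malcev}, a subgroup $G_2\le G_1$ of controlled index acts on each abelian chief factor by matrices that are simultaneously triangularizable over the algebraic closure. So $G_3=[G_2,G_2]$ acts unitriangularly on the abelian chief factors and trivially on the others. Hence some iterated commutator $[H,G_3,\dots,G_3]$ is trivial. Since $G/H$ is nilpotent, so is $G_3$.
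\end{proof}

\section{Networks and nilpotency}

In this section we are in the situation of Theorem \ref{thm:BE} or Theorem \ref{thm:local}, so \BE{} or \WB{} holds.

\subsection{Random networks}

The first and last pieces of a geodesic are far from independent. The next proposition provides broken geodesics $z,x,x',z'$ that still cannot be shortened by $K$, but for which the orbits of the four vertices have bounded joint density.

\begin{proposition}\label{prop:network}
There is a controlled constant $C_0$ with the following property. For every section $K$ of $H$ there is a probability measure $\PP$ on the set of $(z,x,x',z')\in U_1^4$ such that:
\begin{enumerate}[label=(\alph*)]
\item Almost surely, $1\notin S_K(z,x)\,S_K(x,x')\,S_K(x',z')$.
\item Almost surely, $(x,x')$ is regular and the oscillation of $\phi$ on its segment is at most $C_0$.
\item The law of each of $(z,x)$, $(x,x')$ and $(x',z')$ is at most $C_0\nu^2$.
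\item $\PP(E)\le C_0\nu^4(E)$ for every $K^4$-invariant Borel set $E\subset U_1^4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $z,y,y',z'$ independently with law $\nu|_{U_0}$. Let $(x,x')$ minimize
\[
\mathcal E(x,x')=\tfrac12\big(d(z,x)^2+d(x,x')^2+d(x',z')^2+d(x,Ky)^2+d(x',Ky')^2\big)
\]
on $N\times N$. Let $\hat y\in Ky$ be nearest to $x$, and $\hat y'\in Ky'$ nearest to $x'$. We make these choices in a Borel way. The \emph{neighbors} of $x$ are $z,\hat y,x'$, and those of $x'$ are $z',\hat y',x$.

Comparison with $\mathcal E(z,z')$ shows that the five edges have length at most $2\diam U_0$. So the four outer edges lie in $U_1$. If shortcuts as in (a) satisfied $a_1a_2a_3=1$, then $(a_1x,a_1a_2x')$ would have smaller energy. This proves (a).

The point $x$ minimizes $r_z^2+r_{\hat y}^2+r_{x'}^2$. Each term is locally semiconcave. At a cut point, the second difference quotients of a squared distance function are unbounded below \cite[Proposition 2.5]{CMS}. Hence $x$ forms a regular pair with each of its neighbors, and
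\begin{equation}\label{eq:junction}
\ell(z,x)+\ell(\hat y,x)+\ell(x',x)\ge0 .
\end{equation}
The same holds at $x'$. The functions to which we apply Lemma \ref{lem:contact} below are minima of sums of squared distances and constants, so they are locally semiconcave.

\smallskip
\emph{Step 1: Laplacian bounds.} We claim that there is a controlled $\Lambda$ such that the following event has probability at least $\frac12$: property (b) holds, and $\ell(w,v)\le\Lambda$ whenever $v\in\{x,x'\}$ and $w$ is a neighbor of $v$. We call such networks \emph{good}. Under \WB{} every network is good, by \eqref{eq:ellW}. So assume \BE.

Fix $y,y',z'$. Then $x$ minimizes $F+\frac12r_z^2$, where $F$ is obtained by minimizing the other four terms of $\mathcal E$ over $x'$. The function $F$ does not depend on $z$. Put
\[
F_*(v)=\min_\xi\big(\tfrac12F(\xi)+\tfrac12d(\xi,v)^2\big),
\]
and let $c$ be the midpoint of $x$ and $z$. We have $d(\xi,v)^2+d(v,z)^2\ge\frac12d(\xi,z)^2$, with equality for $(\xi,v)=(x,c)$. So $c$ minimizes $F_*+\frac12r_z^2$, and $\frac12F(x)+\frac12r_x^2$ is an upper barrier for $F_*$ at $c$. Lemma \ref{lem:contact}, with $X=U_1$, shows that the event $\ell(x,c)\le-t$ has probability at most $Ce^{-t}$. By Lemma \ref{lem:twopoint}(2), there is a controlled $\Lambda_1$ such that $\ell(z,x)\le\Lambda_1$ with probability at least $\frac78$.

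The same argument applies to $y$ in $\bar N=N/K$, which we give the push-forward of $\nu$. Indeed, the image $\bar x$ of $x$ minimizes $\frac12r_{\bar y}^2$ plus a locally semiconcave function that does not depend on $y$. In particular $(\bar y,\bar x)$ is regular, so $\ell(\bar y,\bar x)=\ell(\hat y,x)$. The argument also applies to $z'$ and $y'$.

Thus all four outer edges satisfy the bound $\Lambda_1$ with probability at least $\frac12$. In that event, \eqref{eq:junction} and its analogue at $x'$ give $\ell(x',x)\ge-2\Lambda_1$ and $\ell(x,x')\ge-2\Lambda_1$. Parts (1) and (3) of Lemma \ref{lem:twopoint} complete the proof of the claim.

\smallskip
\emph{Step 2: Density bounds.} From now on we consider only good networks, and we let $\PP$ be the conditional law of $(z,x,x',z')$. Let $\Theta$ be the constant of Lemma \ref{lem:contact} for the Laplacian bound $2\Lambda$ and the radius $16R_0$. Each time we use that lemma at $x$ or $x'$, we vary one neighbor. The barrier is then a constant plus half the sum of the squared distances to the other two neighbors. The sets that arise are Borel images of Borel sets, and hence measurable.

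We have the following three statements, each for an arbitrary measurable set $X$.
\begin{enumerate}[label=(\roman*)]
\item Fix $z,y$. Then $x$ minimizes $\frac12(r_z^2+r_{Ky}^2)+\frac12r_{x'}^2$. So the condition $x\in X$ confines $x'$ to a set of measure at most $\Theta\nu(X)$.
\item Fix $x',y$. In the same way, $x\in X$ confines $z$ to a set of measure at most $\Theta\nu(X)$.
\item Fix $z,y,y'$. Then $x'$ minimizes $F+\frac12r_{z'}^2$, where $F$ is the minimum over $x$ of the other four terms of $\mathcal E$. So $x'\in X$ confines $z'$ to a set of measure at most $\Theta\nu(X)$.
\end{enumerate}
Fix $y,y'$ and a Borel set $E\subset N\times N$. By Fubini's theorem and (i), the condition $(z,x)\in E$ confines $(z,x')$ to a set of measure at most $\Theta\nu^2(E)$. By (ii), so does the condition $(x,x')\in E$. In both cases (iii) then confines $(z,z')$ to a set of measure at most $\Theta^2\nu^2(E)$. The edge $(x',z')$ is symmetric to $(z,x)$. This proves (c) for $C_0\ge2\Theta^2$.

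For (d), fix $z,z'$ and work in $\bar N$. Let $\mathcal E_0(\bar x,\bar x')$ be the minimum, over all lifts, of the first three terms of $\mathcal E$. For fixed $\bar x'$, the point $\bar x$ minimizes $\mathcal E_0(\cdot,\bar x')+\frac12r_{\bar y}^2$. For fixed $\bar y$, the point $\bar x'$ minimizes
\[
\min_\xi\big(\mathcal E_0(\xi,\cdot)+\tfrac12d(\xi,\bar y)^2\big)+\tfrac12r_{\bar y'}^2 .
\]
We use Lemma \ref{lem:contact} twice, as in (ii) and (iii). It shows that a condition $(\bar x,\bar x')\in\bar E$ confines $(\bar y,\bar y')$ to a set of measure at most $\Theta^2$ times that of $\bar E$. Integrating over $z,z'$ proves (d).
\end{proof}

\subsection{Conjugation on abelian sections}

\begin{proposition}\label{prop:abelian}
There is a controlled $\ep_0>0$ with the following property. Let $G'\le G$ be generated by a subset of $\Gamma(\ep_0)$. Let $A=H_1/H_0$ be an abelian section of $H$ such that $G'$ normalizes $H_0$ and $H_1$. Then there is a chain of $G'$-invariant subgroups
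\[
A=A_0\ge A_1\ge\dots\ge A_l=1,\qquad l\le C,
\]
such that $G'$ acts on each $A_i/A_{i+1}$ through a group of order at most $C$.
\end{proposition}

\begin{proof}
Enlarge $C_0$ so that $\nu(U_2)^2\le C_0$. By Proposition \ref{prop:sections}, every subgroup of $A$ has at most $r$ generators, with $r$ controlled. We fix the controlled constants
\[
\delta=\frac1{100C_0^2},\qquad q=\lceil1/\delta\rceil!\,,\qquad Q=q^r,\qquad m=4Qj,
\]
where $j$ is the least integer with $(1-\delta^2)^j\le\delta/(4Q^3)$.

Let $\mathcal T\subset U_1\times U_1$ be the set of pairs with the property in Proposition \ref{prop:network}(b). Define $\rho$ by
\[
\rho\,\nu^2=\frac1m\sum_{i=1}^m(\Pi_i)_*\big(\nu^2|_{\mathcal T}\big).
\]
Recall that $\nu$ is proportional to $e^{2\phi}\mu$. By Lemma \ref{lem:pieces}(2) and the oscillation bound, we may take $0\le\rho\le L$ everywhere, for a controlled $L\ge1$. The function $\rho$ is supported in $U_2\times U_2$, and $\int\rho\le C_0$. For a subgroup $K\le A$, put
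\[
\rho_K(v,w)=\frac1{|K|}\sum_{a\in K}\rho(v,aw).
\]

\emph{Claim.} Every $G'$-invariant $K\le A$ with $|K|\ge LQ/\delta$ has a $G'$-invariant subgroup $K'$ such that $G'$ acts on $K/K'$ through a group of controlled order, and
\begin{equation}\label{eq:increment}
\|\rho_{K'}-\rho_K\|_{L^1(\nu^2)}\ge\frac1{32C_0}.
\end{equation}

The claim implies the proposition. Indeed, apply it repeatedly, starting from $A$. The functions $\rho_K$ are orthogonal projections of $\rho$ onto nested subspaces of $L^2(U_2\times U_2)$, so their successive differences are orthogonal. By \eqref{eq:increment}, each difference has squared norm at least $(32C_0)^{-2}C_0^{-1}$, while $\|\rho\|_2^2\le LC_0$. After a controlled number of steps we therefore reach a subgroup of order less than $LQ/\delta$. That subgroup serves as the last factor.

To prove the claim, put $K^\circ=\{a^q:a\in K\}$. Its index in $K$ is at most $Q$, and we have $L/|K|\le\delta$ and $1/|K^\circ|\le\delta$. For a measure $\lambda$ on $K$ and a character $\chi$, write $\hat\lambda(\chi)=\sum_a\lambda(a)\chi(a)$.

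\smallskip
\emph{Step 1: The subgroup $K'$.} Let $\tau=\delta^2/(4LQ^4)$. For a pair $(v,w)$, let $\Spec(v,w)$ be the set of characters $\chi$ of $K$ such that
\[
\Big|\sum_{a\in S_{K^\circ}(v,bw)}\chi(a)\Big|\ge\tau|K|\qquad\text{for some }b\in K .
\]
Since $K$ is abelian, this set depends only on the orbits $Kv$ and $Kw$. It is also equivariant under $G'$.

The sets $bS_{K^\circ}(v,bw)=\{a\in bK^\circ:d(v,aw)<d(v,bw)\}$ form at most $Q$ nested families. In each family we can select at most $3/\tau$ members so that every member differs from a selected one in at most $\tau|K|/2$ elements. By Parseval's identity, a subset of $K$ has at most $4/\tau^2$ character sums of modulus at least $\tau|K|/2$. Therefore
\[
|\Spec(v,w)|\le\Sigma:=12Q/\tau^3 .
\]

Let $P(\chi)$ be the $\nu^2$-measure of the pairs in $U_1\times U_1$ whose spectrum contains $\chi$. Then $\sum_\chi P(\chi)\le C_0\Sigma$. Call $\chi$ \emph{popular} if $P(\chi)\ge\delta/\Sigma$.

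If $\chi$ is popular and $\psi\in G'\cap\Gamma(1)$, then $\psi\chi$ lies in the spectra of a set of pairs in $U_2\times U_2$ of measure at least $\delta/\Sigma$. At most $k=\lceil C_0\Sigma^2/\delta\rceil$ characters have this property. Take $\ep_0=1/k$. By \ref{G:orbit}, the $G'$-orbits of the popular characters together contain at most $k$ characters. Let $K'$ be the common kernel of these characters. It is $G'$-invariant, and $G'$ acts on $K/K'$ through a group of order at most $k!$.

\smallskip
\emph{Step 2: Typical networks.} For a pair $e=(v,w)$ in $U_2\times U_2$, put
\[
\omega(e)=\frac1{|K|}\sum_{a\in S_K(e)}\rho(v,aw).
\]
Call $e$ \emph{heavy} if $\omega(e)\ge\delta$, and \emph{light} otherwise. For heavy $e$, let $\lambda_e$ be the probability measure on $S_K(e)$ proportional to $a\mapsto\rho(v,aw)$. Then $\lambda_e\le L/(\delta|K|)$.

Almost every orbit $\{(v,aw):a\in K\}$ is linearly ordered by length. By considering its longest light pair, we see that the sum of $\rho$ over its light pairs is at most $\delta|K|+L\le2\delta|K|$. So the integral of $\rho$ over all light pairs is at most $2C_0\delta$.

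Now take a random network for $K$ from Proposition \ref{prop:network}, and cut $(x,x')$ into $m$ pieces. By (b) and (c),
\begin{equation}\label{eq:piecelaw}
\text{the law of a uniformly chosen piece is at most } C_0\,\rho\,\nu^2 .
\end{equation}
Call the network \emph{typical} if the following three conditions hold.
\begin{itemize}
\item At least half of the pieces are heavy.
\item $S_{K^\circ}(z,x)$ and $S_{K^\circ}(x',z')$ each have at least $\delta|K^\circ|$ elements.
\item Every character in $\Spec(z,x)\cap\Spec(x',z')$ is popular.
\end{itemize}
The first fails with probability at most $4C_0^2\delta$, by \eqref{eq:piecelaw} and Markov's inequality. The second fails with probability at most $4C_0^2\delta$, by (c) and Lemma \ref{lem:shortcuts}(1). By (d), the third fails with probability at most
\[
C_0\sum_{\chi\text{ not popular}}P(\chi)^2\le C_0^2\delta .
\]
So the network is typical with probability at least $\frac12$.

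\smallskip
\emph{Step 3: Fourier analysis.} Call a heavy pair $e$ \emph{narrow} if $|\hat\lambda_e(\chi)|\ge1-\delta^2$ for some popular $\chi$ with $\chi^q\ne1$. We show that at least $m/4$ pieces of a typical network are narrow.

Suppose not. Then there are $m/4=Qj$ heavy pieces that are not narrow. Divide them into $Q$ batches of $j$ pieces. For each of these pieces $e$, choose an element of $K$ with law $\lambda_e$, independently. Among the $Q+1$ products over the first $0,1,\dots,Q$ batches, two agree modulo $K^\circ$. There are at most $Q^2$ runs of consecutive batches. So for one such run, the convolution $\lambda$ of the corresponding measures $\lambda_e$ satisfies $\lambda(K^\circ)\ge Q^{-2}$. This convolution has at least $j$ factors. By Lemma \ref{lem:shortcuts}(2), it is supported in $S_K(x,x')$.

Let $\alpha$ and $\alpha'$ be the uniform probability measures on $S_{K^\circ}(z,x)$ and $S_{K^\circ}(x',z')$. By (a), the convolution $\alpha*\lambda*\alpha'$ vanishes at $1$. That is,
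\begin{equation}\label{eq:fourier}
\sum_\chi\hat\alpha(\chi)\,\hat\lambda(\chi)\,\hat\alpha'(\chi)=0 .
\end{equation}
By Parseval's identity, $\sum|\hat\alpha|^2$ and $\sum|\hat\alpha'|^2$ are at most $Q/\delta$, and $\sum|\hat\lambda|^2\le L/\delta$. We split the sum \eqref{eq:fourier} into three parts, and estimate the last two by the Cauchy--Schwarz inequality.
\begin{itemize}
\item The characters with $\chi^q=1$ are those trivial on $K^\circ$. They contribute $[K:K^\circ]\,\lambda(K^\circ)\ge Q^{-2}$.
\item The other characters in $\Spec(z,x)\cap\Spec(x',z')$ are popular, so they satisfy $|\hat\lambda|\le(1-\delta^2)^j$. Their contribution has modulus at most $(1-\delta^2)^jQ/\delta\le\frac14Q^{-2}$.
\item For every remaining character, $|\hat\alpha|$ or $|\hat\alpha'|$ is at most $\tau Q/\delta$. Their contribution has modulus at most $2\tau Q\sqrt{LQ}/\delta^2\le\frac12Q^{-2}$.
\end{itemize}
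This contradicts \eqref{eq:fourier}. Hence a uniformly chosen piece of a random network is narrow with probability at least $\frac18$. By \eqref{eq:piecelaw},
\begin{equation}\label{eq:narrow}
\int_{\{\text{narrow pairs}\}}\rho\,d\nu^2\ge\frac1{8C_0}.
\end{equation}

\emph{Step 4: The increment.} Consider an orbit that is linearly ordered by length. Let $\mathcal N$ be $|K|^{-1}$ times the sum of $\rho$ over its narrow pairs. Suppose there is a narrow pair, and let $e=(v,w)$ be the longest one. Then $\mathcal N\le\omega(e)+\delta$.

Let $\chi$ be a character that makes $e$ narrow, and let $\zeta=\hat\lambda_e(\chi)/|\hat\lambda_e(\chi)|$. Put
\[
Z=\{a\in K:|\chi(a)-\zeta|\le2\delta\}.
\]
Since $\int|\chi-\zeta|^2d\lambda_e\le2\delta^2$, we have $\lambda_e(Z)\ge\frac12$. Since $\chi^q\ne1$, the order of $\chi$ exceeds $1/\delta$, so $|Z|\le2\delta|K|$. Since $\chi$ is popular, $Z$ is a union of cosets of $K'$. Therefore
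\begin{align*}
\frac1{|K|}\sum_{a\in K}|\rho_{K'}-\rho_K|(v,aw)
&\ge\frac1{|K|}\sum_{a\in Z}(\rho-\rho_K)(v,aw)\\
&\ge\tfrac12(\mathcal N-\delta)-2\delta\rho_K(v,w).
\end{align*}
The resulting inequality is trivial for orbits without narrow pairs. Integrating it over $U_2\times U_2$ and using \eqref{eq:narrow}, we get
\[
\|\rho_{K'}-\rho_K\|_{L^1}\ge\frac1{16C_0}-3\delta C_0\ge\frac1{32C_0}.
\]
This proves the claim.
\end{proof}

\subsection{The nilpotent subgroup}

\begin{proof}[Proof of Theorems \ref{thm:BE} and \ref{thm:local}]
By \eqref{eq:index} and \ref{G:index}, a subgroup of $G$ of controlled index is generated by elements of $\Gamma(C\ep)$. So Proposition \ref{prop:abelian} applies to it once $\ep$ is small enough. We use this twice.

First take $G'=G$. An abelian chief factor has no proper nontrivial invariant subgroup, so $G$ acts on it through a group of controlled order. The nonabelian chief factors have controlled order themselves. Hence the common centralizer $G_1$ of all chief factors has controlled index in $G$. It is nilpotent, because $G/H$ is.

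It remains to bound the step. Let $A$ be maximal among the abelian subgroups of $H\cap G_1$ that are normal in $G_1$. Then $A$ is its own centralizer in $H\cap G_1$. Otherwise the image of this centralizer would be a nontrivial normal subgroup of the nilpotent group $G_1/A$. It would then contain a nontrivial central element, and adjoining a lift of that element would enlarge $A$.

Apply Proposition \ref{prop:abelian} to $G'=G_1$ and $A$. Let $G_2\le G_1$ be the common centralizer of the factors $A_i/A_{i+1}$. It has controlled index. Write $\gamma_k(G_2)$ for its lower central series. The three subgroups lemma gives $[A_i,\gamma_k(G_2)]\le A_{i+k}$, where $A_i=1$ for $i\ge l$. So $\gamma_k(G_2)$ centralizes $A$ when $k\ge l$. If $k$ also exceeds the step of $G/H$, then $\gamma_k(G_2)$ lies in $H\cap G_1$, and hence in $A$. Thus $\gamma_{k+l}(G_2)=1$ for a controlled $k$.

So $G_2$ has controlled step and controlled index in $\Gamma$. Since $G$ has a controlled number of generators, so does $G_2$, by \ref{G:index}.
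\end{proof}

\begin{remark}
The only ineffective ingredient above is \ref{G:BGT}. It is not needed when $M$ is closed, $\pi_1(M)$ is finite and $\Ric_f\ge0$. In that case we can scale the metric until $\widetilde M$ has small diameter, and take $H=G=\Gamma$. So for closed manifolds with $\Ric_f>0$, and in particular with $\Ric>0$, the proof gives an effective constant $C(n)$.
\end{remark}

\end{document}
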